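\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Hdim}{Hdim}
\DeclareMathOperator{\Pdim}{Pdim}
\DeclareMathOperator{\UMdim}{\overline{Mdim}}
\DeclareMathOperator{\LMdim}{\underline{Mdim}}

\begin{document}

\title[Julia sets containing one critical point]{The Packing Dimension of Julia Sets Containing One Critical Point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a rational map with no parabolic cycles or rotation domains, whose Julia set contains at most one critical point. We prove that the Hausdorff, packing and Minkowski dimensions of the Julia set coincide, and that they equal the hyperbolic dimension when the Julia set has zero area. Nothing is assumed about the critical orbit, and Cremer points are allowed. The result applies to every quadratic rational map without parabolic cycles or Siegel disks, and it gives equality of the dimensions for every polynomial $z^d+b$ without a Siegel disk.
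\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a rational map of degree at least $2$ or a transcendental entire function, and write $f^n$ for its $n$th iterate. The \textit{Fatou set} $\cF(f)$ is the largest open set on which the iterates are normal, and the \textit{Julia set} $\cJ(f)$ is its complement. See \cite{Mil} for background.

For transcendental functions, the Hausdorff and packing dimensions of $\cJ(f)$ can be far apart. Stallard's examples \cite{Sta} have every Hausdorff dimension in $(1,2)$, and by Rippon and Stallard \cite{RS} they all have packing dimension $2$. Building on Bishop \cite{Bis18}, Burkart \cite{Bur} found the first examples with packing dimension strictly between $1$ and $2$. In these examples the two dimensions are close together, and the reason is that they agree for the hyperbolic polynomial on which the construction is based. This leads back to a basic question about polynomials and rational maps. Must the two dimensions agree when there is no hyperbolicity at all? Our main result is the following.

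\begin{theorem}\label{main}
Let $f$ be a rational map of degree at least $2$ with no parabolic cycles, Siegel disks or Herman rings. Suppose that $\cJ(f)$ contains at most one critical point, of any multiplicity. Then
$$\Hdim \cJ(f)=\Pdim \cJ(f)=\LMdim \cJ(f)=\UMdim \cJ(f).$$
If $\cJ(f)$ has zero area, the common value is the hyperbolic dimension of $f$.
\end{theorem}

The critical orbit may be dense in $\cJ(f)$. The map may have a Cremer point or be infinitely renormalizable, and we need no a priori bounds. In two much studied families the hypothesis on critical points is automatic.

\begin{corollary}\label{families}
The conclusions of Theorem \ref{main} hold for
\begin{enumerate}
\item every quadratic rational map with no parabolic cycle and no Siegel disk;
\item every polynomial $z^d+b$, $d\ge2$, with no Siegel disk.
\end{enumerate}
\end{corollary}

Equality of the dimensions is due to Sullivan \cite{Sul} for hyperbolic maps, and to Denker and Urba\'nski \cite{DU92} for parabolic maps; see also McMullen \cite{McM}. It was extended to maps with some expansion along the critical orbits by Przytycki \cite{Prz98}, Graczyk and Smirnov \cite{GS}, and Rivera-Letelier and Shen \cite{RLS}. For finitely generated Kleinian groups the corresponding results are in Bishop and Jones \cite{BJ} and Bishop \cite{Bis96}. The paper \cite{Bis96} also shows, for a large class of rational maps with Julia set of zero area, that the upper Minkowski dimension is bounded by the exponent of convergence of the Poincar\'e series.

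The closest earlier work is that of Avila and Lyubich \cite{AL08}. They proved the conclusions of Theorem \ref{main} for Feigenbaum maps, and noted that their argument applies to a wider class. They also showed that a Feigenbaum Julia set with periodic combinatorics and positive area has hyperbolic dimension less than $2$. Such Julia sets exist \cite{AL22}, so the area hypothesis cannot be dropped from the last sentence of Theorem \ref{main}.

We should explain how our setting differs. As far as we know, the earlier arguments use either expansion along the critical orbit or a piece of $\cJ(f)$ which that orbit avoids. For neutral quadratic polynomials, control of the critical orbit comes from the a priori bounds of Dudko and Lyubich \cite{DL}. We have none of this, and we have no Yoccoz puzzle either. Instead we use hyperbolic area, an idea that we take from Ye's new proof of Sullivan's no wandering domains theorem \cite{Ye}. We also follow the radius of univalence of an inverse branch as it decreases, as in \cite{Prz98,Prz99,LPS}. The errors in those papers depend on the number of iterates. Ours must depend only on the size of the final disk, and most of the work goes into achieving this.

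Avila and Lyubich point out that it is not known whether the exponent of the Poincar\'e series equals the hyperbolic dimension in general. We prove that it does in our class, whatever the area of the Julia set.

\begin{theorem}\label{exponent}
Let $f$ be as in Theorem \ref{main}, with $\cF(f)\neq\emptyset$. Then the hyperbolic dimension of $f$ equals the critical exponent of a Whitney decomposition of $\cF(f)$. It also equals the exponent of convergence of the series $\sum_{n}\sum_{f^n(w)=y}|(f^n)'(w)|^{-s}$, taken in the spherical metric, at every $y\in\cF(f)$ outside the closure of the critical orbits.
\end{theorem}

We do not settle the question for all rational maps. Our proof does not cover rotation domains, parabolic cycles together with a critical point in $\cJ(f)$, or several critical points in $\cJ(f)$.

\section{Outline of the Proof}

Let $\delta$ be the hyperbolic dimension and $\mu$ a conformal measure of exponent $\delta$. We will prove an analogue of Sullivan's shadow lemma: if $w\in\cF(f)$ is at distance $r$ from $\cJ(f)$, then the disk of radius $2r^{1-\epsilon}$ about $w$ has measure at least a constant times $r^{\delta+\epsilon}$. This bounds the number of Whitney squares of size $r$, and the theorems follow.

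A disk of radius about $r$ around $w$ is mapped conformally by an iterate $f^n$ to a disk of definite size in the Fatou set. To carry measure back to $w$, we must continue the inverse branch across a piece of the Julia set, where the critical orbit may block it. The time $n$ can be larger than any given function of $r$.

Sections 3 to 6 contain the tools. The main one is that $f$ increases hyperbolic area, apart from a bounded loss near the critical point $c$.

In Section 7 we show that the orbit of $w$ stays at distance at least $\exp(-\log^p(1/r))$ from $c$. We measure the disk around $w$ in a sequence of hyperbolic metrics. Its size can grow by at most a factor $O(1/r)$, and we show that it has to grow as the orbit approaches $c$. There are two arguments, according to whether the time needed to escape from a neighborhood of $c$ increases quickly or slowly as the neighborhood shrinks.

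In Sections 8 and 9 we try to continue the inverse branch at many test points at once. We cut the time interval $[0,n]$ into a small number of pieces. On each piece, either the time at most doubles or the critical orbit is almost periodic. In both cases only a few test points are lost, so one of them survives. Section 10 completes the proof.

\section{Hausdorff, Packing, and Minkowski Dimension}

For a compact set $K\subset\bC$, the lower and upper Minkowski dimensions are the lower and upper limits of $\log N(K,r)/\log(1/r)$ as $r\to0$, where $N(K,r)$ is the least number of disks of radius $r$ that cover $K$. We refer to \cite{BP} for Hausdorff and packing dimension. We need only that $\Pdim K$ and $\LMdim K$ both lie between $\Hdim K$ and $\UMdim K$.

The \textit{critical exponent} $\alpha(K)$ is the infimum of those $s$ for which $\sum\diam(Q)^s$ converges, where $Q$ runs over the Whitney squares of $\bC\setminus K$ near $K$. Equivalently, it is the infimum of those $s$ for which
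\begin{equation}\label{whitney}
\int_{0<\dist(w,K)<1}\dist(w,K)^{s-2}\,dA(w)<\infty .
\end{equation}

\begin{lemma}[{\cite[Lemma 2.6.1]{BP}}]\label{tricot}
If $K$ has zero area, then $\UMdim K=\alpha(K)$.
\end{lemma}

The \textit{hyperbolic dimension} $\delta$ of $f$ is the supremum of the Hausdorff dimensions of compact invariant sets on which $f$ is expanding. Thus $\delta\le\Hdim\cJ(f)$. When $\cJ(f)\subset\bC$, a probability measure $\mu$ on $\cJ(f)$ is \textit{$s$-conformal} if $\mu(f(E))=\int_E|f'|^s\,d\mu$ for every Borel set $E\subset\cJ(f)$ on which $f$ is injective.

\begin{theorem}[\cite{DU91,Prz93}; see also \cite{McM}]\label{conformal}
There is a $\delta$-conformal measure, and there is no $s$-conformal measure with $s<\delta$.
\end{theorem}

A conformal measure charges every open set that meets $\cJ(f)$. Indeed, images of null sets are null, and some iterate of the open set covers $\cJ(f)$.

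\section{Some Function Theory}

We write $B(z,s)$ for a Euclidean disk and $\rho_X$ for the density of the hyperbolic metric of curvature $-1$ on an open set $X\subset\bC$, taken on each component separately. Always $\rho_X(z)\le2/\dist(z,\partial X)$. If $a\ne a'$ lie outside $X$ and $|z-a|\le K|a-a'|$, then comparison with $\bC\setminus\{a,a'\}$ gives
\begin{equation}\label{twopoints}
\rho_X(z)\ge \frac{1}{C(K)\,|a-a'|}.
\end{equation}

\begin{lemma}\label{harnack}
Let $z\in Y\subset X$ and $g=\log(\rho_Y/\rho_X)$. There is an absolute constant $C$ such that, if $e^{4D}g(z)\le1/C$, then:
\begin{enumerate}
\item $g\le Ce^{4D}g(z)$ on the $Y$-ball of radius $2D$ about $z$;
\item for $D'\le D$, the $X$-ball of radius $D'$ about $z$ lies in the $Y$-ball of radius $(1+Ce^{4D}g(z))D'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The inclusion $Y\to X$ has hyperbolic derivative $e^{-g}$. By the Schwarz--Pick lemma for derivatives \cite{Bea}, the quantity $(1-e^{-g})/(1+e^{-g})$ changes by a factor of at most $e^{4D}$ over $Y$-distance $2D$. This gives (1). For (2), follow an $X$-geodesic from $z$ and use (1) to bound its $Y$-length.
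\end{proof}

The next lemma is a form of the Koebe distortion and one-quarter theorems. When $\zeta=\zeta'$, the difference quotient means the derivative.

\begin{lemma}\label{koebe}
If $g$ is univalent on $B(y,\rho)$ and $|\zeta-y|,|\zeta'-y|\le\rho-s$, then
$$\Big(\frac{s}{2\rho}\Big)^{6}|g'(y)|\le\Big|\frac{g(\zeta)-g(\zeta')}{\zeta-\zeta'}\Big|\le\Big(\frac{2\rho}{s}\Big)^{6}|g'(y)| .$$
\end{lemma}

Finally we need the minimum modulus estimate that comes from Cartan's lemma \cite[Lecture 11]{Lev}.

\begin{lemma}\label{cartan}
Given $r_1<r_2<r_3$, there is $C$ with the following property. Let $\psi$ be holomorphic with $|\psi|\le1$ on $B(0,r_3)$, and suppose that $\max_{|z|\le r_1}|\psi|\ge b$, where $0<b\le1/2$. Then $|\psi|\ge b^C$ on some circle $|z|=s$ with $r_1\le s\le r_2$.
\end{lemma}

\section{Escape Times and Levels}

From now until the last two proofs of the paper, $f$ is as in Theorem \ref{main}, the Fatou set is not empty, and $J=\cJ(f)$ contains exactly one critical point $c$. Let $\ell$ be the local degree at $c$ and put $v=f(c)$. Every point of $\cF(f)$ is attracted to one of finitely many attracting cycles, and we may assume that $\infty$ lies on one of them. The letter $C$ denotes constants that depend only on $f$ and may change from line to line.

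Take small closed disks around the attracting periodic points whose union is mapped into its own interior, and let $A$ be a preimage of this union under a high iterate. Then $A$ has finitely many components, none of them a point, and $f(A)\subset\operatorname{int}A$. We may assume that $\operatorname{int}A$ contains the poles and all critical points other than $c$. Put
$$A_m=f^{-m}(A),\qquad X_m=\widehat\bC\setminus A_m,\qquad \rho_m=\rho_{X_m}.$$
The sets $X_m$ are bounded and open, they decrease to $J$, and $f$ maps $X_{m+1}$ properly onto $X_m$. We write $D_m(z,R)$ for a hyperbolic ball in $X_m$. The \textit{escape time} $e(z)$ of $z\in\cF(f)$ is the least $m$ with $z\in A_m$. Since $J$ has no interior,
\begin{equation}\label{dense}
\sup_{z\in X_m}\dist(z,A_m)\to0\quad\text{as } m\to\infty .
\end{equation}
For a closed curve $\gamma$, let $\hat\gamma$ be the union of $\gamma$ and its bounded complementary components.

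\begin{lemma}[Small Curves]\label{hull}
There is $\epsilon_1>0$ with the following properties.
\begin{enumerate}
\item Let $\gamma$ be a closed curve such that $f^j(\gamma)$ lies in $X_0$ and has diameter less than $\epsilon_1$ for $0\le j\le k$. Then $f^j(\hat\gamma)\subset\widehat{f^j(\gamma)}$ for these $j$, and $\hat\gamma\subset X_k$.
\item Let $V\subset X_0$ be a domain of diameter less than $\epsilon_1$ on which $f$ is not injective. Then $f(V)$ contains a closed curve $\gamma$ with $v\in\hat\gamma$. If $V$ misses $B(c,s)$, then $\hat\gamma\supset f(B(c,s/C))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\epsilon_1$ be less than the diameter of every component of $A$. Then $\widehat{f^j(\gamma)}$ misses $A$, so it contains no pole, and (1) follows from the maximum principle. For small $\epsilon_1$, the domain $V$ in (2) lies in a neighborhood of $c$ where $f=v+\varphi^\ell$ with $\varphi$ conformal. Let $\gamma$ be the image of a path in $V$ joining two points with the same image. It passes through $v$ or winds around it. If $V$ misses $B(c,s)$, then $\gamma$ stays at distance $s^\ell/C$ from $v$.
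\end{proof}

\begin{lemma}\label{perfect}
There is $M$ such that for all $m$, all $a\in A_m\cap\bC$ and all $s>0$, some $a'\in A_m$ satisfies $s/M\le|a'-a|\le s$.
\end{lemma}

\begin{proof}
Otherwise $X_m$ contains an annulus about $a$ whose middle circle $\gamma$ has $\rho_m$-length at most $2\pi^2/\log M$. By the Schwarz lemma, $f^j(\gamma)$ has Euclidean length at most $C/\log M$ for $j\le m$. For large $M$, Lemma \ref{hull} gives $a\in X_m$, which is false.
\end{proof}

Together with \eqref{twopoints}, this gives a constant $C_1$ such that
\begin{equation}\label{density}
\frac{1}{C_1\dist(z,A_m)}\le\rho_m(z)\le\frac{2}{\dist(z,A_m)} .
\end{equation}
Put $\sigma_m=\dist(c,A_m)$. If $\phi$ is a $1$-Lipschitz function with $\phi\ge\dist(\cdot,A_m)$, then \eqref{density} shows that
\begin{equation}\label{lipschitz}
e^{-C_1D}\phi(z)\le\phi(z')\le e^{C_1D}\phi(z)\qquad\text{for } z'\in D_m(z,D).
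\end{equation}
We will apply this to $\dist(\cdot,A_m)$, to $|\cdot-z|+\dist(z,A_m)$ and to $|\cdot-c|+\sigma_m$. In particular, by \eqref{dense}, balls $D_m(z,D)$ of a fixed radius have diameter less than $\epsilon_1$ once $m$ is large.

The Julia set is uniformly perfect \cite{MdR}. So, after increasing $M$, Lemma \ref{perfect} also holds for $J$ at all scales $s\le s_0$. Fix $K=10+4C_1$.

\begin{lemma}[Branching]\label{branch}
There is $\eta\in(0,1)$ with the following property. Let $Z$ be $J$ or one of the sets $A_m$. Let $y\notin Z$ and $d_0=\dist(y,Z)$, with $d_0\le s_0$ if $Z=J$. For each $k$ there are $2^k$ points $y_i$ at distance $d=\eta^kd_0$ from $Z$ such that the disks $B(y_i,Kd)$ are disjoint and lie in $B(y,Kd_0)$. Each $y_i$ is joined to $y$ by a path in $B(y,Kd_0)\setminus Z$ with $\int|dz|/\dist(z,Z)\le Ck$.
\end{lemma}

\begin{proof}
By induction it is enough to treat $k=1$. Let $a\in Z$ be nearest to $y$, and choose $a'\in Z$ with $d_0/(10M)\le|a'-a|\le d_0/10$. The first path runs from $y$ straight toward $a$. The second follows the first until it meets the circle about $a$ through $a'$, and then runs along this circle toward $a'$. Stop each path when its distance to $Z$ first equals $\eta d_0$. Both have length at most $2d_0$, and their ends are at least $d_0/(10M)-\eta d_0$ apart. Any $\eta<1/(10M(2K+1))$ will do.
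\end{proof}

We measure closeness to $c$ by the disks $B_j=B(c,e^{-j})$, and call $j$ the \textit{level}. Only large levels will occur. Let $m(j)$ be the least escape time of a point of $B_j$, that is, the least $m$ with $\sigma_m<e^{-j}$. Choose $x_j\in A_{m(j)}$ with $|x_j-c|=\sigma_{m(j)}$.

\begin{lemma}[Levels and Return Times]\label{levels}
There are constants $\kappa>0$ and $C_2$ such that:
\begin{enumerate}
\item $\sigma_{m+1}\ge\kappa\sigma_m$, and hence $\kappa e^{-j}\le\sigma_{m(j)}<e^{-j}$;
\item if $q\ge1$ and $f^q(B_j)$ meets $B_j$, then $q\ge q(j):=m(j-C_2)/(C_2\,j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $f^m$ sends $B(c,\sigma_m)$ into the bounded set $X_0$ and sends $c$ into $J$. By the Schwarz lemma it sends $B(c,\kappa\sigma_m)$ into $X_1$. This is (1).

For (2), let $g=f^q$ and $x,g(x)\in B_j$. We claim that, if $C_2$ is large, then $\sigma_m\le\sigma_{m-q}/2$ whenever $m\ge q$ and $\sigma_m\ge e^{C_2-j}$. Suppose not. As $g$ maps $B(c,\sigma_m)$ into $X_{m-q}$, the Schwarz lemma and \eqref{lipschitz} show that $g(B(c,\sigma_m/2))\subset B(c,C\sigma_m)$. Since $g'(c)=0$, we get $|g'|\le1/4$ on $B'=B(c,\sigma_m/C)$, for a larger $C$. For large $C_2$, the points $x$ and $g(x)$ lie in the middle quarter of $B'$. Then $g$ maps $B'$ compactly into itself, which contradicts $c\in J$.

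Applying the claim repeatedly from $m=m(j-C_2)-1$ gives $e^{-j}\le2^{-\lfloor m/q\rfloor}\sigma_0$. Thus $m/q\le Cj$, and (2) follows after increasing $C_2$.
\end{proof}

Fix $m_1\ge3$ so large that each $y\in X_{m_1}$ satisfies $\dist(y,J)\le s_0$ and $B(y,3K\dist(y,J))\subset X_0$. Every critical value of an iterate lies in $A\cup J$. So on a disk in $X_0\setminus J$ all inverse branches of all iterates are defined, and they take values in $X_0$. For $w\in X_{m_1}\setminus J$ put $n(w)=e(w)-m_1-1$.

\begin{lemma}[Whitney Disks]\label{disks}
There is $\theta\in(0,1/2)$ with the following property. Let $w\in X_{m_1}\setminus J$, $r=\dist(w,J)$, $n=n(w)$ and $Q(w)=B(w,\theta r)$. Then $1/(Cr)\le|(f^n)'(w)|\le C/r$. The map $f^n$ is injective on $Q(w)$, and $Q(w)$ is disjoint from all of its forward images. The sets $Q_t=f^t(Q(w))$, $0\le t\le n$, are disjoint, lie in $X_1$, and satisfy $\diam Q_t\le\dist(Q_t,J)/5$. The escape time varies by at most $2$ on $Q(w)$.
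\end{lemma}

\begin{proof}
The point $y=f^n(w)$ has escape time $m_1+1$. Such points lie in a compact subset of $X_0\setminus J$, which contains no periodic point. So there is a small $r_1$, independent of $y$, such that $B(y,r_1)$ misses its forward images and has escape times between $m_1$ and $m_1+2$. The upper bound on the derivative is the Schwarz lemma, since $f^n$ omits $J$ on $B(w,r)$. The other statements follow from Koebe's theorems, applied to the inverse branches on $B(y,\dist(y,J))$, once $\theta$ is so small that $f^n(Q(w))\subset B(y,r_1)$.
\end{proof}

\section{The Area Lost at the Critical Point}

Call a closed set $P$ \textit{admissible} if $A\subset P\subset\cF(f)$ and $f(P)\subset P$. We write $\rho^P$ and $\area^P$ for hyperbolic density and area in its complement. On $Y=\widehat\bC\setminus f^{-1}(P)$ we have two metrics, $\rho_Y$ and $\rho^*=|f'|\,\rho^P\circ f$. The Schwarz lemma gives $\rho_Y\ge\rho^P$ and $\rho_Y\ge\rho^*$. Let $\nu^P$ be the measure on $Y$ with density $\rho_Y^2-(\rho^*)^2$. If $f$ is injective on $S$ and almost all of $S$ lies in $Y$, then
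\begin{equation}\label{arealoss}
\area^P(f(S))\ge\area^P(S)-\nu^P(S).
\end{equation}
Parts (1) and (3) of the next lemma are estimates of the kind used in \cite{Ye}.

\begin{lemma}\label{defect}
Let $P$ be admissible.
\begin{enumerate}
\item The total mass of $\nu^P$ is at most $2\pi(\ell-1)$.
\item If $P$ contains $x_j,x_{j+1},\dots,x_{j+h}$, then $\nu^P(\bC\setminus B_j)\le Ce^{-h/C}$.
\item If $P\setminus A$ is finite, then $\area^P(X_1)\le C+2\pi\,\#(P\setminus A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $u=\log(\rho_Y/\rho^*)$, and let $d^*(z)$ be the $\rho^*$-distance from $z$ to $c$. The inverse branch of $f$ that sends $f(z)$ to $z$ continues to the ball of radius $d^*(z)$ in the universal cover of the complement of $P$. By the Schwarz lemma,
\begin{equation}\label{coth}
0\le u\le\log\coth(d^*/2).
\end{equation}
Hence $u\to0$ at $\partial Y$. On $Y\setminus\{c\}$ we have $\Delta u=\rho_Y^2-(\rho^*)^2\ge0$. Extend $u$ by zero. It is then subharmonic off $c$ and has compact support, and $u+(\ell-1)\log|z-c|$ is smooth near $c$. So for every smooth $\chi\ge0$ that vanishes near $c$ and equals $1$ far from $c$,
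$$\int\chi\,d\nu^P\le\int u\,\Delta\chi\,dA .$$
Letting the cutoff shrink to $c$ gives (1).

For (2) we may assume that $h$ is large. Take $\chi=0$ on $B_{j+1}$ and $\chi=1$ off $B_j$, with $|\Delta\chi|\le Ce^{2j}$. It is enough to show that $d^*\ge h/C$ on $B_j\setminus B_{j+1}$. The points $f(x_i)$ lie in $P$, at distance comparable to $e^{-\ell i}$ from $v$. Applying \eqref{twopoints} to two of them gives $\rho^P(f(z))\ge1/(C|f(z)-v|)$ on $B_j\setminus B_{j+h}$. Thus $\rho^*(z)\ge1/(C|z-c|)$ on this annulus, as required.

For (3), apply the argument for (1) to $u=\log(\rho^P/\rho_0)$. This shows that each puncture adds at most $2\pi$ to the area. The $\rho_0$-area of $X_1$ is finite.
\end{proof}

\begin{lemma}[Large Balls Do Not Wander for Long]\label{wander}
There are constants $D_1$ and $K_1$ with the following property. For each $m\ge1$ and $y\in X_m$ there are a compact set $E\subset D_m(y,D_1)$ and an admissible set $P\subset A_m$ such that, whenever $f^T$ is injective on $E$ and $E,f(E),\dots,f^T(E)$ are disjoint subsets of $X_1$, we have
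$$T\le K_1m\qquad\text{and}\qquad\area^P(f^T(E))\ge1 .$$
\end{lemma}

\begin{proof}
Apply Lemma \ref{branch} with $Z=A_m$, and let $E$ be the union of the closed disks of radius $d/2$ about the $y_i$. For each $i$ take a point $a_i\in A_m$ nearest to $y_i$, and a point $a_i'\in A_m$ with $d/M\le|a_i'-a_i|\le d$. Let $P$ consist of $A$ and the forward orbits of these points, so that $\#(P\setminus A)\le2^{k+1}m$. By \eqref{twopoints}, $\area^P(E)\ge2^k/C$. Fix $k$ so that this is at least $2\pi\ell$. By \eqref{arealoss}, disjointness and Lemma \ref{defect}(1), each set $f^s(E)$ with $s\le T$ has area at least $1$. Lemma \ref{defect}(3) now bounds $T$.
\end{proof}

\section{Fatou Orbits Stay Away From the Critical Point}

We use the notation $Q_t$ and $n(w)$ of Lemma \ref{disks}.

\begin{theorem}\label{depth}
There is $p\ge2$ such that the following holds whenever $r=\dist(w,J)>0$ is small enough. Let $L=\log(1/r)$ and $N=\lceil L^p\rceil$. Then $Q_t\cap B_N=\emptyset$ for $0\le t\le n(w)$, and
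$$n(w)\le r^{-3}m(2N).$$
\end{theorem}

Let $h=\lceil C_3L\rceil$, where $C_3$ is so large that the bound in Lemma \ref{defect}(2) is at most $r^{10}$. We say that $P$ is \textit{shielded at level $j$} if it contains $x_j,\dots,x_{j+h}$.

The second assertion follows from the first. Let $P$ consist of $A$ and the orbits of $x_N,\dots,x_{N+h}$. By \eqref{arealoss}, each $Q_t$ has $\area^P(Q_t)\ge\area^P(Q_0)-r^{10}\ge r^2/C$. These sets are disjoint, so Lemma \ref{defect}(3) gives $n(w)\le Cr^{-2}h\,m(N+h)$.

We prove the first assertion by contradiction. Suppose that some $Q_t$ meets $B_N$. For $j\le N$, let $t_j$ be the first time at which $Q_t$ meets $B_j$. Then $Q_{t_j}\subset B_{j-1}$. For integers $j$ with $N/2\le j\le N-2h$ put
$$P_j=A_{m(j+h)},\qquad P_j'=A_{m(j-h)}\cup\{\text{the forward orbits of } x_j,\dots,x_{j+h}\}.$$
Both sets are admissible and shielded at level $j$, and $P_j'\subset P_j$. By Lemma \ref{levels}(1), $P_j$ misses $B_{N-1}$. Being forward invariant, it misses $Q_t$ for all $t\le t_N$.

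Let $P$ be $P_j$ or $P_j'$. For $z\in Q_0$ write $z_t=f^t(z)$ and
$$\lambda_t^P=\rho^P(z_t)\,|(f^t)'(z)|,\qquad E_t^P=\log\frac{\rho^{f^{-1}(P)}(z_t)}{\rho^P(z_t)}\ge0 .$$
Then $(\lambda_{t+1}^P)^2=(\lambda_t^P)^2e^{2E_t^P}-\omega_t^P$, where $\omega_t^P\ge0$ is a function of $z$ whose integral over $Q_0$ is $\nu^P(Q_t)$. The sum of these integrals over $t<t_j$ is at most $r^{10}$. There are at most $2N$ sets $P$. So we can fix a point $z$ in the middle half of $Q_0$ at which $\sum_{t<t_j}\omega_t^P\le r^7$ for all of them. Since $\lambda_0^P\ge1/C$, we get $1/C\le\lambda_t^P\le C/r$ for $t\le t_j$, the upper bound being the Schwarz lemma. We also get
\begin{equation}\label{monotone}
\log\lambda_{t'}^P-\log\lambda_t^P\ge\sum_{t\le s<t'}E_s^P-r^6\qquad(t\le t'\le t_j).
\end{equation}
Define $S(j)=\log\lambda_{t_j}^{P_j}$. Then $-C\le S(j)\le L+C$. For $a<b$, changing the metric at time $t_a$ and then using \eqref{monotone} gives
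\begin{equation}\label{gain}
S(b)-S(a)\ge\log\frac{\rho^{P_b}(z_{t_a})}{\rho^{P_a}(z_{t_a})}+\sum_{t_a\le s<t_b}E_s^{P_b}-r^6\ge-r^6 .
\end{equation}
We will show that $S$ increases by more than $2L$.

\begin{lemma}[Fast Growth of Escape Times]\label{fast}
There is a constant $\gamma_0>0$ such that, if $b\ge a+4h$ and $q(b-h)>3K_1m(a+h)$, then $S(b)-S(a)\ge\gamma_0$.
\end{lemma}

\begin{proof}
Suppose that $S(b)-S(a)<\gamma_0$. Put $m=m(a+h)$, $m'=m(b+h)$, $T=t_b-t_a$ and $V_s=f^s(D_m(z_{t_a},D_1))$. We may assume that $K_1\ge1$.

By \eqref{gain} and Lemma \ref{harnack}(2), if $\gamma_0$ is small then $V_0\subset D_{m'}(z_{t_a},2D_1)$. The same lemma, applied to $X_{m'+1}\subset X_{m'}$, shows that the step from time $t$ to time $t+1$ multiplies the radius by at most $1+CE_t^{P_b}$. These numbers have product at most $2$. Therefore
$$V_s\subset D_{m'}(z_{t_a+s},4D_1)\qquad(0\le s\le T).$$
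In particular each $V_s$ has diameter less than $\epsilon_1$. Put $b'=b-2h$ and $T'=t_{b'}-t_a$. By \eqref{lipschitz},
$$V_T\subset B_{b-h},\qquad V_{T'}\subset B_{b'-C},\qquad V_s\cap B_{b'+C}=\emptyset\quad(s<T').$$

We claim that $f$ is injective on $V_s$ for $s<T'$. If not, the two parts of Lemma \ref{hull} show that $f^{T-s}$ maps a disk $B_{b'+C}$ into $B_{b-h}=B_{b'+h}$. This contradicts $c\in J$.

Next, suppose that $V_s$ meets $V_{s+q}$, where $1\le q\le T-s$. Then $V_{T-q}$ meets $V_T$. A common point and its image under $f^q$ both lie in $B_{b-h}$. So $q\ge q(b-h)>3K_1m$ by Lemma \ref{levels}(2).

Take $E\subset V_0$ and $P$ from Lemma \ref{wander}, and apply that lemma with the time $\min(T',\lfloor K_1m\rfloor+1)$. Its first conclusion shows that this minimum is $T'$. Its second gives $\area^P(f^{T'}(E))\ge1$. But $f^{T'}(E)\subset B_{b'-C}$ with $b'\ge a+2h$, while $P\subset A_m$ is at distance at least $\kappa e^{-a-h}$ from $c$. So this area is at most $Ce^{-2h}$, a contradiction.
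\end{proof}

\begin{lemma}[Slow Growth of Escape Times]\label{slow}
If $b=a+2h$ and $m(b+h)\le(1+\tau)m(a)$, then $S(b)-S(a)\ge\big(Ch(1+N\tau)\big)^{-C}-r^6$.
\end{lemma}

\begin{proof}
We have $P_a\subset P_b'\subset P_b$. Apply \eqref{monotone} to $P_b'$, and put $y=z_{t_b}$. This gives
$$S(b)-S(a)+r^6\ge\log\big(\rho^{P_b}(y)/\rho^{P_b'}(y)\big).$$
Choose $l=a+h+C$ so that $B_l$ misses $P_a$. We count the points of $P_b'$ in $B_l$. They lie on $h+1$ orbits, each of which starts with escape time at most $m(b+h)$. Points of $B_l$ have escape time at least $m(a)$, so each orbit makes all its visits to $B_l$ within time $\tau m(a)$. The visits are at least $q(l)\ge m(a)/(C_2N)$ apart. Hence $B_l$ contains at most $n_0=(h+1)(1+C_2N\tau)$ points of $P_b'$.

Apply Lemma \ref{branch} to $y$ and $Z=P_b$, with the least $k$ such that $2^k>n_0$. Since $y$ and $x_b$ lie in $B_{b-1}$, all the disks $B(y_i,Kd)$ lie in $B_l$. One of them misses $P_b'$. At its center, $\rho^{P_b'}\le2/(Kd)$ and $\rho^{P_b}\ge1/(C_1d)$, so the ratio of the densities is at least $2$. The center is within $\rho^{P_b}$-distance $Ck$ of $y$. By Lemma \ref{harnack}(1), the logarithm of the ratio at $y$ is at least $e^{-Ck}/C$.
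\end{proof}

\begin{proof}[Proof of Theorem \ref{depth}]
Divide the range of $j$ into $\lceil2L/\gamma_0\rceil$ consecutive intervals of length at least $N/(CL)$. Since $S$ varies by at most $L+C$, one of these intervals $[a,b]$ fails the hypothesis of Lemma \ref{fast}. By the definition of $q(b-h)$, this means that
$$m(b-h-C_2)\le CN\,m(a+h).$$
The interval $[a+h,\,b-h-C_2]$ contains at least $N/(CL^2)$ disjoint blocks of length $3h$. On at least half of them, $\log m(j)$ increases by at most $CL^2(\log N)/N$. On each such block Lemma \ref{slow} applies with $Ch(1+N\tau)\le L^4$, and $S$ increases by at least $L^{-4C}-r^6$. Using \eqref{gain} between the blocks, we find that $S$ increases by at least $NL^{-C}$ in total, where $C$ does not depend on $p$. For large $p$ this exceeds $2L$, which is a contradiction.
\end{proof}

\section{When the Critical Orbit Stalls}

The density $\rho_m(v)$ increases to infinity with $m$, but it may be almost constant for a very long time. We show that the critical orbit is then almost periodic.

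\begin{lemma}\label{stall}
There are positive constants $\gamma_1$, $m_2$, $K_2$ and $D_2$ with the following property. Suppose that $m\ge m_2$, $T\ge4K_2m$ and $\rho_T(v)\le e^{\gamma_1}\rho_m(v)$. Then there are $s\ge0$ and $q\ge1$ with $s+q\le K_2m$, and a path $\Gamma$ from $f^s(v)$ to $f^{s+q}(v)$ of hyperbolic length at most $D_2$ in $X_{\lceil3T/4\rceil}$.
\end{lemma}

\begin{proof}
Put $V_j=f^j(D_m(v,D_1))$. For small $\gamma_1$, Lemma \ref{harnack} gives $V_0\subset D_T(v,2D_1)$, and hence $V_j\subset D_{T-j}(f^j(v),2D_1)$. Choose $m_2$ so that these balls have diameter less than $\epsilon_1$ when $T-j\ge m_2$. Take $K_2=K_1+3$. By Lemma \ref{wander}, one of two things happens.

The first possibility is that $V_s$ meets $V_{s+q}$ for some $s+q\le K_1m+1$. Then there is a path of length at most $4D_1$ in $X_{T-s-q}$, and we are done.

The second is that $f$ is not injective on $V_{q-1}$ for some $q\le K_1m+1$. By Lemma \ref{hull}, $V_q$ contains a closed curve $\gamma$ with $v\in\hat\gamma\subset X_{m'}$, where $m'=T-q-m_2\ge\lceil3T/4\rceil$. Let $d=\dist(f^q(v),A_{T-q})$. By \eqref{lipschitz}, $\gamma$ has diameter at most $Cd$ and is at distance at least $d/C$ from $A_{T-q}\supset A_{m'}$. Any segment from $\hat\gamma$ to $A_{m'}$ crosses $\gamma$, so $\hat\gamma$ is also at distance at least $d/C$ from $A_{m'}$. Join $v$ to $\gamma$ by a segment in $\hat\gamma$, and continue to $f^q(v)$ inside $D_{T-q}(f^q(v),2D_1)$. This path has bounded length in $X_{m'}$, and we take $s=0$.
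\end{proof}

\section{Extending Inverse Branches Across the Julia Set}

Let $w$ be a Fatou point with $r=\dist(w,J)$ small. Put $L=\log(1/r)$, $n=n(w)$ and $y=f^n(w)$. In this section $N=\lceil(2L)^p\rceil$. Let $k$ be an integer with $\log L\le k\le L^{1/2}$. Lemma \ref{branch}, with $Z=J$, gives $2^k$ \textit{test points} $y_i$ at distance $d=\eta^k\dist(y,J)$ from $J$.

For $0\le t\le n$, continue the branch of $f^{-t}$ that sends $y$ to $f^{n-t}(w)$ along the path to $y_i$. This defines a branch $g_{i,t}$ on $B(y_i,d)$. Koebe's theorem, applied along the path, gives
\begin{equation}\label{pathdist}
re^{-Ck}\le|g_{i,n}'(y_i)|\le re^{Ck},\qquad|g_{i,n}(y_i)-w|\le re^{Ck}.
\end{equation}
In particular $r^2\le\dist(g_{i,n}(y_i),J)\le r^{1/2}$. Applying Theorem \ref{depth} to these points and to $w$, we get
\begin{equation}\label{known}
g_{i,t}(y_i)\notin B_N\quad(0\le t\le n),\qquad n\le r^{-3}m(2N).
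\end{equation}

We call the sets $g_{i,t}(Q(y_i))$ the \textit{cores}. Each core contains the disk of radius $\theta d\,|g_{i,t}'(y_i)|/4$ about $g_{i,t}(y_i)$. For fixed $i$ the cores are disjoint, by Lemma \ref{disks}. That lemma, applied along the paths, also shows that escape times on the disks $Q(y_i)$ are at most $Ck$. An orbit therefore visits these disjoint disks at most $Ck$ times, so no point lies in more than $Ck$ cores. These two facts let us count cores by comparing areas.

\begin{theorem}\label{extend}
There is a constant $C_*$ with the following property, for all small $r$. Let $4d\le R\le d^{1/2}$ and $\Theta=N^2R/d$. If $2^k>\Theta^{C_*}$, then one of the branches $g_{i,n}$ extends univalently to $B(y_i,R/2)$.
\end{theorem}

Note that $B(y_i,R)\subset X_0$ and $k\le\Theta$. We may assume that $\log\Theta\le k$. Put
$$\alpha=R/N^2,\qquad H=\lceil\Theta^{90}\rceil,\qquad\beta=R\,\Theta^{-b},$$
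where $b$ is a large constant to be chosen. Constants that depend on $b$ are written $C(b)$. Let $m^0=m_2+\max_ie(y_i)$.

An interval of times $[T_1,T_2]$ is \textit{short} if $T_2\le2T_1+1$. It is \textit{stalled} if there are $m\ge m^0$ and $T$ such that $\rho_T(v)\le e^{\gamma_1}\rho_m(v)$ and $4K_2Hm\le T_1<T_2\le T/2$.

\begin{lemma}\label{partition}
The interval $[0,n]$ can be divided into at most $N^2/4$ intervals, each of them short or stalled.
\end{lemma}

\begin{proof}
Let $m^{j+1}$ be the least $m$ with $\rho_m(v)>e^{\gamma_1}\rho_{m^j}(v)$. We have $\dist(v,A_m)\ge\sigma_{m+1}^\ell/C$, so $\rho_m(v)\le Ce^{2\ell N}$ for $m<m(2N)$. Thus at most $CN$ of the times $m^j$ are less than $m(2N)$. Each interval $[m^j,m^{j+1}]$ is a union of at most $C\log\Theta$ short intervals and at most one stalled interval. The interval $[0,m^0]$ needs at most $Ck$ short intervals. By \eqref{known}, $CL$ more short intervals take us from $m(2N)$ to $n$.
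\end{proof}

We go through these intervals in order, and give up $2\alpha$ of the radius on each. At time $0$ all branches are defined on disks of radius $R$. Suppose that we have reached the interval $[T_1,T_2]$ with a radius $\rho\ge R/2+2\alpha$. Consider an index $i$ for which $g_t=g_{i,t}$ extends to $B(y_i,\rho)$ for all $t\le T_1$. Any such extension is univalent, since it is an inverse branch.

For $T_1\le t\le T_2$, let $R_t$ be the largest radius, not exceeding $\rho-\alpha$, to which $g_t$ extends. We say that $i$ is \textit{lost} at the first time that $R_t<\rho-2\alpha$, and we ignore later times. A \textit{cut} is a time $t$ with $\Delta_t:=R_{t-1}-R_t>0$. It is \textit{large} if $\Delta_t\ge\beta$.

The only critical value of $f$ in $X_0$ is $v$. So at a cut there is a point $\zeta_t$ with $|\zeta_t-y_i|=R_t$ and $g_{t-1}(\zeta_t)=v$, such that $g_t(\zeta)\to c$ as $\zeta\to\zeta_t$. Consequently
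\begin{equation}\label{shadow}
g_s(\zeta_t)=f^{t-1-s}(v)\qquad(0\le s\le t-1).
\end{equation}
The image under $g_{t-1}$ of the segment $[y_i,\zeta_t]$ has diameter at least $e^{-\ell N}/C$. Otherwise its lift by $g_t$, which ends at $c$, would lie in $B_N$, contrary to \eqref{known}. By Lemma \ref{koebe},
\begin{equation}\label{segment}
e^{-\ell N}/C\le\diam g_{t-1}([y_i,\zeta_t])\le R\,(2R/\Delta_t)^6\,|g_{t-1}'(y_i)| .
\end{equation}

\begin{lemma}[Large Cuts Are Rare]\label{large}
Over the whole interval $[0,n]$, at most $\Theta^{C(b)}$ indices $i$ have a large cut.
\end{lemma}

\begin{proof}
At a large cut $t$, put $\lambda=\theta d\,|g_{t-1}'(y_i)|/4$. By \eqref{segment}, the core $g_{t-1}(Q(y_i))$ contains a disk of radius $\lambda$ within distance $\Theta^{C(b)}\lambda$ of $v$, and $e^{-\ell N}\Theta^{-C(b)}\le\lambda\le C$. By comparing areas, each dyadic range of $\lambda$ accounts for at most $\Theta^{C(b)}$ cores. There are at most $\Theta^{C(b)}$ such ranges.
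\end{proof}

\begin{lemma}[Short Intervals]\label{short}
If $b$ is large, an index with no large cut is not lost on a short interval.
\end{lemma}

\begin{proof}
For a cut $t$, put $a_t=|(f^{t-1})'(v)|=1/|g_{t-1}'(\zeta_t)|$. We claim that each dyadic range contains at most $\Theta^C$ of the numbers $a_t$, where $C$ does not depend on $b$.

Let $t$ be the first cut in the range, let $t'$ be a later one, and put $s=t'-t$. Since the interval is short, $s\le T_1$. So $g_s$ is univalent on $B(y_i,\rho)$, and $\zeta_{t'}$ is at distance at least $\alpha$ from the boundary of this disk. By \eqref{shadow},
$$g_s(\zeta_{t'})=\zeta_t,\qquad|g_s'(\zeta_{t'})|=a_t/a_{t'}\in[1/2,2].$$
By Lemma \ref{koebe}, the core $g_s(Q(y_i))$ contains a disk of radius $R\,\Theta^{-C}$ within distance $R\,\Theta^C$ of $\zeta_t$. Different $t'$ give disjoint cores, and the claim follows.

We have three bounds for $\Delta_t$. First, $\Delta_t<\beta$ by assumption. Second, $\Delta_t\le Ca_t$, because $g_{t-1}$ maps $B(\zeta_t,\Delta_t)$ univalently into the bounded set $X_0$. Third, \eqref{segment} and Lemma \ref{koebe} give $\Delta_t\le CR\,(Re^{\ell N}/a_t)^{1/12}$. Use the second bound when $a_t\le\beta$, the third when $a_t\ge Re^{\ell N}(R/\beta)^{12}$, and the first in between. Summing over dyadic ranges gives
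$$\sum_t\Delta_t\le\Theta^C\beta\,(N+b\log\Theta),$$
which is less than $\alpha$ when $b$ is large.
\end{proof}

\begin{lemma}[Stalled Intervals]\label{stalled}
If $b$ is large, at most $\Theta^{C(b)}$ indices with no large cut are lost on a given stalled interval.
\end{lemma}

\begin{proof}
Take $s$, $q$ and $\Gamma$ from Lemma \ref{stall}, and put $z_*=f^{s+q}(v)$. Note that $Hq\le T_1$. For a cut $t$ put $\tau=t-1-s-q$, so that $Hq\le\tau\le T/2$. The path $\Gamma_t=f^\tau(\Gamma)$ joins $f^{t-1-q}(v)$ to $\zeta_t$. Call the cut \textit{tight} if $\diam\Gamma_t\le\beta$.

\textit{Step 1: an index whose cuts are all tight is not lost.} Put $\Lambda=\Theta^{13}$, and take $b$ so large that $5H\Lambda^2\beta\le\alpha$. If $t$ is tight, then $\Gamma_t\subset B(y_i,\rho-\alpha/2)$. For $j<H$, the paths $g_{jq}(\Gamma_t)$ and $f^{\tau-jq}(\Gamma)$ are lifts of $\Gamma_t$ with a common endpoint, by \eqref{shadow}. They are therefore equal, and so $g_{jq}(\Gamma_t)$ joins $g_{(j+1)q}(\zeta_t)$ to $g_{jq}(\zeta_t)$. By Lemma \ref{koebe} its diameter is at most $\Lambda\beta\,|g_{jq}'(y_i)|$.

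Let $j_*$ be the least $j$ with $|g_{jq}'(y_i)|\notin[\Lambda^{-1},\Lambda]$, if there is such a $j\le H$, and let $j_*=H$ otherwise. This number does not depend on $t$. Then
\begin{equation}\label{fixed}
|g_{jq}(\zeta_t)-\zeta_t|\le H\Lambda^2\beta\qquad(j\le j_*).
\end{equation}
Suppose that there is at least one cut. If no $j\le H$ left the range $[\Lambda^{-1},\Lambda]$, then the $H$ disjoint cores $g_{jq}(Q(y_i))$ would contain disks of radius $\theta d/(4\Lambda)$ with centers within $2\Lambda^2R$ of $\zeta_t$. Comparing areas would give $H\le C\Theta^{80}$, which is false. So $g=g_{j_*q}$ has $|g'(y_i)|\notin[\Lambda^{-1},\Lambda]$.

By Lemma \ref{koebe}, the difference quotients of $g$ on the closed disk of radius $\rho-\alpha$ have modulus outside $(1/2,2)$. With \eqref{fixed}, this shows that $|\zeta_t-\zeta_{t'}|\le4H\Lambda^2\beta$ for any two cuts. The first cut is not large. So the total loss of radius is at most $\beta+4H\Lambda^2\beta\le\alpha$.

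\textit{Step 2: few indices have a cut that is not tight.} Let $t$ be such a cut. Put $m'=\lceil3T/4\rceil$ and $\lambda=\dist(z_*,A_{m'})$. Let $\varphi$ be the universal covering map from $\bD$ onto the component of $X_{m'}$ that contains $z_*$, with $\varphi(0)=z_*$. Put $\psi=f^\tau\circ\varphi-\zeta_t$, so that $\psi(0)=0$.

The map $f^\tau\circ\varphi$ takes values in $X_{m'-\tau}$. We have $y_i\in A_{m'-\tau}$, because $m'-\tau\ge T/4\ge m^0$. So by \eqref{density} and \eqref{lipschitz}, on the hyperbolic disk of radius $D_2+3$ about $0$,
$$|\psi|\le CR,\qquad|\varphi-z_*|\le C\lambda,\qquad|\varphi'|\ge\lambda/C .$$
Since the cut is not tight, $|\psi|\ge\beta/2$ somewhere within hyperbolic distance $D_2$ of $0$. Lemma \ref{cartan} gives a disk $U$ about $0$, of hyperbolic radius at most $D_2+1$, such that $|\psi|\ge\beta_1=R\,\Theta^{-C(b)}$ on $\partial U$. We may take $\beta_1\le\beta$. Also $|\psi'|\le CR$ on $U$.

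On the convex set $W=B(\zeta_t,\beta_1)\cap B(y_i,R_{t-1})$ the branch $g_\tau$ is defined, and $g_\tau(\zeta_t)=z_*$. Lift it through $\varphi$ along segments from $\zeta_t$, starting at $0$. The lift $u$ satisfies $\psi(u(\zeta))=\zeta-\zeta_t$, so it never reaches $\partial U$. Hence $g_\tau=\varphi\circ u$ with $u(W)\subset U$. It follows that $|g_\tau-z_*|\le C\lambda$ and $|g_\tau'|\ge\lambda/(CR)$ on $W$.

The set $W$ contains a disk of radius $\beta_1/2$. At its center, $\lambda/(CR)\le|g_\tau'|\le C\lambda/\beta_1$. By Lemma \ref{koebe}, the core $g_\tau(Q(y_i))$ contains a disk of radius $\lambda\Theta^{-C(b)}$ within distance $\lambda\Theta^{C(b)}$ of $z_*$. Neither $z_*$ nor $\lambda$ depends on $i$ or $t$. Comparing areas, there are at most $\Theta^{C(b)}$ such cores.
\end{proof}

\begin{proof}[Proof of Theorem \ref{extend}]
Fix $b$ large enough for Lemmas \ref{short} and \ref{stalled}. By Lemma \ref{partition} we give up at most $2\alpha\cdot N^2/4=R/2$ of the radius. By the last three lemmas, at most $N^2\Theta^{C(b)}\le\Theta^{C_*}$ indices are ever lost. There are $2^k$ indices, so one remains.
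\end{proof}

\section{The Packing Dimension of $\cJ(f)$}

Let $\delta$ be the hyperbolic dimension, and let $\mu$ be the $\delta$-conformal measure of Theorem \ref{conformal}.

\begin{theorem}[Shadow Estimate]\label{mass}
For every small $\epsilon>0$ there is $\kappa_\epsilon>0$ such that
$$\mu\big(B(w,2r^{1-\epsilon})\big)\ge\kappa_\epsilon\,r^{\delta+\epsilon}\qquad\text{whenever } 0<r=\dist(w,J)\le1 .$$
\end{theorem}

\begin{proof}
We take $\epsilon<1/4$ so small that $\eta^{-\epsilon C_*}\le\sqrt2$. Let $r_*$ be a small number that depends only on $f$ and $\epsilon$. Since $\mu$ charges every open set meeting $J$, we can choose $\kappa_\epsilon$ so that the estimate holds for $r\ge r_*$. We continue by induction on the dyadic size of $r$.

Let $r<r_*$, and assume the estimate for all points at distance at least $2r$ from $J$. In the setting of Section 9, take $k=\lceil10C_*\log N\rceil$ and $R=8d^{1-\epsilon}$. Then
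$$\Theta^{C_*}=(8N^2d^{-\epsilon})^{C_*}\le CN^{2C_*}2^{k/2}<2^k .$$
By Theorem \ref{extend}, some branch $g=g_{i,n}$ is univalent on $B(y_i,4d^{1-\epsilon})$. Put $B=B(y_i,2d^{1-\epsilon})$. By \eqref{pathdist} and Koebe's theorem, $|g'|\ge re^{-Ck}$ on $B$, and $g(B)\subset B(w,re^{Ck})$.

Both $e^{Ck}$ and $1/d$ are bounded by fixed powers of $\log(1/r)$. So for small $r_*$ we have $d\ge2r$ and $g(B)\subset B(w,2r^{1-\epsilon})$. The induction hypothesis applies at $y_i$, and conformality gives
$$\mu(g(B))\ge(re^{-Ck})^\delta\,\mu(B)\ge(re^{-Ck})^\delta\,\kappa_\epsilon\,d^{\delta+\epsilon}\ge\kappa_\epsilon\,r^{\delta+\epsilon}.$$
The smallness required of $r_*$ does not depend on $\kappa_\epsilon$, so the induction closes.
\end{proof}

\begin{corollary}\label{alpha}
The critical exponent $\alpha(J)$ is at most $\delta$.
\end{corollary}

\begin{proof}
Let $F_r$ be the set of $w$ with $r\le\dist(w,J)<2r$. Choose a maximal subset of $F_r$ whose points are $4(2r)^{1-\epsilon}$ apart. The disks of Theorem \ref{mass} about these points are disjoint, so there are $O(r^{-\delta-\epsilon})$ of them. Hence $F_r$ has area $O(r^{2-\delta-3\epsilon})$. Summing over dyadic $r$, we see that \eqref{whitney} holds for $s>\delta+3\epsilon$.
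\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{exponent}]
If $\cJ(f)$ contains no critical point, then $f$ is hyperbolic and both theorems are classical \cite{Sul}. If $\cJ(f)$ has positive area, all four dimensions in Theorem \ref{main} equal $2$. In the remaining case of that theorem our standing assumptions hold and $J$ has zero area. Lemma \ref{tricot} and Corollary \ref{alpha} then give
$$\delta\le\Hdim J\le\UMdim J=\alpha(J)\le\delta .$$
The packing and lower Minkowski dimensions lie in between, which proves Theorem \ref{main}.

For Theorem \ref{exponent}, let $\delta_y$ be the exponent of convergence of the series at $y$. Sullivan's construction \cite{Sul} produces a $\delta_y$-conformal measure, so $\delta_y\ge\delta$ by Theorem \ref{conformal}.

For the reverse inequality, note that $y$ is not periodic. So only finitely many of its preimages lie in $A_{m_1+1}$, and all the others are preimages of finitely many points $y'$ with escape time $m_1+1$. For the preimages $w$ of one such point, the disks $Q(w)$ are disjoint, as in the proof of Lemma \ref{disks}. By that lemma, the term of the series belonging to $w$ is comparable to $\dist(w,J)^s$. So the series converges whenever \eqref{whitney} holds. Therefore $\delta\le\delta_y\le\alpha(J)\le\delta$.
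\end{proof}

\begin{proof}[Proof of Corollary \ref{families}]
A quadratic rational map has no Herman ring \cite{Shi}. In case (1), either $\cJ(f)$ is the sphere and there is nothing to prove, or there is an attracting cycle. The cycle attracts one of the two critical points, so Theorem \ref{main} applies.

In case (2), the only finite critical point is $0$. If there is no parabolic cycle, Theorem \ref{main} applies. If there is one, it attracts $0$, so $\cJ(f)$ contains no critical point. The conclusions are then known \cite{DU92,McM}.
\end{proof}

\end{document}
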